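# Square identities beyond Hurwitz–Radon: the exponent √2, and a new bound over the reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We write the product of two sums of $n$ squares as a sum of $O(n^{\sqrt2}\log^3 n)$ squares of complex bilinear forms. The best previous bound was $O(n^{1.62})$, due to Hrubeš. The recent Euclidean pricing theorem implies that the exponent $\sqrt2$ is optimal. Over $\mathbb R$, and even over $\mathbb Z[1/2]$, we show that $n^2\,2^{-(\log n)^{3/10}}$ squares suffice for large $n$. This improves the Hurwitz–Radon bound $O(n^2/\log n)$ by more than any power of $\log n$.

## 1. Introduction

A *square identity of size $[r,s,N]$* over a commutative ring $R$ is a polynomial identity

$$(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=f_1^2+\dots+f_N^2,$$

where the $f_k(x,y)$ are bilinear forms over $R$. Hurwitz's problem asks for the least possible $N$, which we denote by $\sigma_R(r,s)$. Put $\sigma_R(n)=\sigma_R(n,n)$. All logarithms are to base 2.

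### Previous results

Morier-Genoud and Ovsienko [MO, Theorem 4] used their generalized octonion algebras to give explicit identities of size $[2^m,\rho(2^m),2^m]$ for $4\nmid m$. Here $\rho(2^m)=2m+O(1)$ is the Hurwitz–Radon function. The Hurwitz–Radon theorem says that this size is optimal when $r=N$ (see [Sh]), so any improvement in size must concern the general problem. Splitting the variables into blocks, these identities give

$$\sigma_{\mathbb Z}(n)=O(n^2/\log n).\tag{1}$$

Later families, such as those of [LMO], did not change this order of magnitude.

In 2024 Hrubeš [Hr] proved that $\sigma_{\mathbb C}(n)=O(n^{1.62})$, and the same bound in positive characteristic. To my knowledge this is the best previous upper bound over those fields, and (1) is the best previous upper bound over $\mathbb R$ and $\mathbb Q$. The real and complex problems do differ: Zhang and Zhu [ZZ] showed that $\sigma_{\mathbb C}(12)<\sigma_{\mathbb R}(12)$.

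Hrubeš, Wigderson and Yehudayoff [HWY] showed that a lower bound $\sigma_{\mathbb C}(n)\ge n^{1+\varepsilon}$ implies exponential lower bounds for non-commutative circuits. Raz [Ra, §1.1] reports that Liu and Sra have recently obtained such a lower bound using work of OpenAI on Euclidean prices of tensors.

### New results

For $r,s\ge2$ put
$$L=L(r,s)=\sqrt{(\log r)^2+(\log s)^2}.$$
For $r=s=n$ we have $2^L=n^{\sqrt2}$.

**Theorem A.** *For all $r,s\ge2$ there are bilinear forms $f_k(x,y)$, $g_k(x,y)$ with integer coefficients such that*
$$(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=\sum_{k=1}^{N}f_kg_k,\qquad N=O(L^3\,2^L).$$
*Consequently, let $\mathbb F$ be a field of characteristic $\ne2$ in which $-1$ is a sum of squares, such as $\mathbb C$, $\mathbb Q(i)$ or any field of odd characteristic. Then $\sigma_{\mathbb F}(r,s)=O_{\mathbb F}(L^32^L)$. In particular,*
$$\sigma_{\mathbb F}(n)=O_{\mathbb F}\big(n^{\sqrt2}\log^3n\big).$$

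**Theorem B.** *For all sufficiently large $n$,*
$$\sigma_{\mathbb R}(n)\le\sigma_{\mathbb Z[1/2]}(n)\le n^2\,2^{-(\log n)^{3/10}}.$$

Both constructions are explicit. The only non-elementary input is a classical asymptotic formula for a partition function.

Combining Theorem A with the Euclidean pricing theorem, stated in Section 4, determines the exponent.

**Corollary C.** *For $\mathbb F$ as in Theorem A,*
$$2^{L-2\sqrt L}\le\sigma_{\mathbb F}(r,s)\le O_{\mathbb F}(L^32^L).$$
*In particular, $\sigma_{\mathbb C}(n)=n^{\sqrt2+o(1)}$.*

I know the work of Liu and Sra only through [Ra], and I claim no novelty for the lower bound. Its derivation is included to show that the two bounds meet. Theorems A and B do not depend on it.

We do not improve (1) for sums of squares of integer forms, and we do not decide whether $\sigma_{\mathbb R}(n)=O(n^{2-\varepsilon})$ for some $\varepsilon>0$.

## 2. Proof of Theorem A

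The *weight* of a finite set $A\subset\{0,1,2,\dots\}$ is
$$w(A)=\sum_{m\in A}(2m+1).$$
Note that $w(A)\equiv|A|\pmod2$. Let $\mathcal A_a$ be the family of sets of weight $a$. Then $q(a)=|\mathcal A_a|$ is the number of partitions of $a$ into distinct odd parts.

Fix $a,b\ge0$ and put $M=a+b$. Let $x,x'$ be vectors of commuting variables indexed by $\mathcal A_a$, and let $y,y'$ be indexed by $\mathcal A_b$. Write $\langle\ ,\ \rangle$ for the standard bilinear pairing.

**Proposition 1.** *The form $\langle x,x'\rangle\langle y,y'\rangle$ is a sum of at most*
$$S(M)=\sum_{0\le e\le M/2}(2e+1)\,q(M-2e)$$
*products, each of the shape $f(x,y)\,g(x',y')$ or $f(x,y')\,g(x',y)$, where $f,g$ are bilinear forms over $\mathbb Z$.*

Since $\log q(m)$ grows like $\sqrt m$, we have $S(2a)=q(a)^{\sqrt2+o(1)}$. This is the source of the exponent.

To prove the proposition we construct a four-linear form $F(z)$ that depends rationally on a parameter $z$. Its value at infinity is $\langle x,x'\rangle\langle y,y'\rangle$. It has two possible poles, and at each of them its first Laurent coefficients have small rank. The residue theorem then gives the decomposition.

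The form $F$ is a four-point function of a free fermion, and the argument is modelled on the contour proof of the commutator formula for vertex algebras [Bo, Ka]. No results from that theory are used.

### 2.1. The rational function

Define four vectors $(P_i(\xi),Q_i(\xi))$ by

| $i$ | $P_i(\xi)$ | $Q_i(\xi)$ |
|---|---|---|
| 1 | $1$ | $\xi$ |
| 2 | $1+\xi$ | $z(1+\xi)+\xi$ |
| 3 | $\xi$ | $1$ |
| 4 | $1+\xi$ | $z(1+\xi)+1$ |

For $i\ne j$ put
$$D_{ij}(\xi,\eta)=P_i(\xi)Q_j(\eta)-Q_i(\xi)P_j(\eta).$$
Direct calculation gives
$$D_{13}=D_{24}=1-\xi\eta.\tag{2}$$
At $\xi=\eta=0$, the values of $D_{12},D_{14},D_{32},D_{34}$ are $z,\ z+1,\ -1,\ -1$. These are units of the ring $\mathcal R=\mathbb Z[z,z^{-1},(z+1)^{-1}]$. We can therefore expand
$$\frac1{D_{ij}(\xi,\eta)}=\sum_{m,n\ge0}K_{ij}^{mn}\,\xi^m\eta^n,\qquad K_{ij}^{mn}\in\mathcal R,\qquad K_{ji}^{nm}=-K_{ij}^{mn}.$$

Work in the exterior algebra on generators $\theta_{i,m}$, where $1\le i\le4$ and $0\le m\le M$. Set
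$$\Omega_{ij}=\Omega_{ji}=\sum_{m,n\le M}K_{ij}^{mn}\,\theta_{i,m}\theta_{j,n},\qquad G=\exp\Big(\sum_{i<j}\Omega_{ij}\Big).$$
If $\lambda_n,\mu_n$ are linear in the generators, the products $\lambda_n\mu_n$ commute and have square zero. Hence
$$\exp\Big(\sum_n\lambda_n\mu_n\Big)=\prod_n(1+\lambda_n\mu_n)=\sum_C\lambda_C\,\bar\mu_C.\tag{3}$$
Here and below, a set as a subscript denotes the product in increasing order, and a bar denotes the product in decreasing order. In particular, the exponential introduces no denominators, so $G$ has coefficients in $\mathcal R$.

For $A,A'\in\mathcal A_a$ and $B,B'\in\mathcal A_b$, let $F_{ABA'B'}(z)$ be the coefficient in $G$ of the monomial
$$\theta_{1,A}\,\theta_{2,B}\,\bar\theta_{4,B'}\,\bar\theta_{3,A'}.\tag{4}$$
Define
$$F(z)=\sum_{A,B,A',B'}F_{ABA'B'}(z)\,x_A\,y_B\,x'_{A'}\,y'_{B'}.$$
Its only possible finite poles are $z=0$ and $z=-1$.

### 2.2. The value at infinity

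**Lemma 2.** *$F$ is regular at infinity, and $F(\infty)=\langle x,x'\rangle\langle y,y'\rangle$.*

*Proof.* For $j\in\{2,4\}$,
$$\frac1{D_{1j}}=\sum_m\xi^m\frac{P_j(\eta)^m}{Q_j(\eta)^{m+1}},\qquad \frac1{D_{3j}}=-\sum_m\xi^m\frac{Q_j(\eta)^m}{P_j(\eta)^{m+1}}.$$
Both $P_j(\eta)$ and $Q_j(\eta)/z$ are units of $\mathbb Z[[z^{-1},\eta]]$. Thus, as $z\to\infty$,
$$K_{1j}^{mn}=O(z^{-m-1}),\qquad K_{3j}^{mn}=O(z^m).$$

For real $z>0$, make the substitution
$$\theta_{1,m}\mapsto z^{m+1/2}\theta_{1,m},\qquad\theta_{3,m}\mapsto z^{-m-1/2}\theta_{3,m}.$$
It does not change the coefficient of (4), because $w(A)=w(A')$. It fixes $\Omega_{13}$ and $\Omega_{24}$, and it makes all coefficients of the other four $\Omega_{ij}$ of size $O(z^{-1/2})$.

So, as $z\to+\infty$, $F_{ABA'B'}(z)$ tends to the coefficient of (4) in $\exp(\Omega_{13}+\Omega_{24})$. By (2), $\Omega_{13}=\sum_m\theta_{1,m}\theta_{3,m}$ and $\Omega_{24}=\sum_m\theta_{2,m}\theta_{4,m}$. By (3), the limit is $\delta_{AA'}\delta_{BB'}$. A rational function with a finite limit as $z\to+\infty$ is regular at infinity. ∎

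### 2.3. The two poles

**Lemma 3.** *With $t=z$, the Laurent expansion of $F$ at $t=0$ has the form*
$$F=\sum_C\Phi_C(x,y;t)\,\Psi_C(x',y';t).$$
*The sum runs over finite sets $C$ with $w(C)\equiv M\pmod2$. The bilinear form $\Phi_C$ has coefficients in $t^{(w(C)-M)/2}\,\mathbb Z[[t]]$, and the bilinear form $\Psi_C$ has coefficients in $\mathbb Z[[t]]$.*

*With $t=z+1$, the same statement holds with $y$ and $y'$ interchanged.*

*Proof.* We treat both cases together. Let $(t,k,l)$ be $(z,2,4)$ or $(z+1,4,2)$, and embed $\mathcal R$ in $\mathbb Z((t))$. Call the indices $1,k$ *left* and the indices $3,l$ *right*. We have
$$Q_k(\xi)=t(1+\xi)\pm\xi,\qquad Q_l(\xi)=t(1+\xi)\pm1,$$
with the upper signs in the first case and the lower signs in the second. Therefore, in $\mathbb Z[[t,\xi]]$:

- for left $i$, $P_i$ is a unit and $Q_i$ lies in the ideal $(t,\xi)$;
- for right $j$, $Q_j$ is a unit.

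*Terms joining left to right.* For left $i$ and right $j$, the geometric series gives
$$\frac1{D_{ij}(\xi,\eta)}=\sum_{n\ge0}\frac{Q_i(\xi)^n}{P_i(\xi)^{n+1}}\cdot\frac{P_j(\eta)^n}{Q_j(\eta)^{n+1}}$$
in $\mathbb Z[[t,\xi,\eta]]$. Writing $[\xi^m]$ for coefficient extraction, put
$$\lambda_n=\sum_{i\text{ left}}\ \sum_{m\le M}\Big([\xi^m]\frac{Q_i^n}{P_i^{n+1}}\Big)\theta_{i,m},\qquad \mu_n=\sum_{j\text{ right}}\ \sum_{m\le M}\Big([\xi^m]\frac{P_j^n}{Q_j^{n+1}}\Big)\theta_{j,m}.$$
These have coefficients in $\mathbb Z[[t]]$. Since $Q_i^n\in(t,\xi)^n$,
$$\operatorname{ord}_t\big(\text{coefficient of }\theta_{i,m}\text{ in }\lambda_n\big)\ge n-m=\frac{(2n+1)-(2m+1)}2.\tag{5}$$
The sum of the four $\Omega_{ij}$ joining left to right is the $t$-adically convergent series $\sum_n\lambda_n\mu_n$. By (3),
$$G=\sum_C\big(e^{\Omega_{1k}}\lambda_C\big)\big(\bar\mu_C\,e^{\Omega_{3l}}\big).\tag{6}$$
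The first factor involves only left generators, and the second only right generators.

*The right factor.* The polynomial $D_{3l}\in\mathbb Z[t,\xi,\eta]$ equals $-1$ at $\xi=\eta=0$. Hence $\Omega_{3l}$, and so the whole right factor, has coefficients in $\mathbb Z[[t]]$.

*The left factor.* The expression
$$t^{-1}D_{1k}(t\xi,t\eta)=(1-\xi)(1+t\eta)\pm\eta$$
is a unit of $\mathbb Z[[t,\xi,\eta]]$. Hence
$$\operatorname{ord}_tK_{1k}^{mn}\ge-m-n-1=-\frac{(2m+1)+(2n+1)}2.\tag{7}$$
Give $\theta_{i,m}$ weight $2m+1$. By (5) and (7), a monomial of weight $W$ occurs in $e^{\Omega_{1k}}\lambda_C$ with a coefficient of order at least $(w(C)-W)/2$. Its degree has the parity of $|C|$, so the coefficient vanishes unless $W\equiv w(C)\pmod2$. The left part of (4) has weight $W=M$.

In the first case, (4) is already a left monomial times a right monomial. In the second case it equals
$$(-1)^b\,(\theta_{1,A}\bar\theta_{4,B'})(\theta_{2,B}\bar\theta_{3,A'}),$$
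because $|B|\equiv|B'|\equiv b\pmod2$. In either case, extracting the coefficient of (4) from (6) gives the stated expansion. ∎

### 2.4. Proof of Proposition 1

By Lemma 2 and the residue theorem,
$$\langle x,x'\rangle\langle y,y'\rangle=\operatorname{Res}_{z=0}\frac{F(z)}z+\operatorname{Res}_{z=-1}\frac{F(z)}z.$$

The first residue is the coefficient of $t^0$ in the first expansion of Lemma 3. Sets with $w(C)>M$ contribute nothing. A set with $w(C)=M-2e$ contributes
$$\sum_{i=0}^{e}\big([t^{-i}]\Phi_C\big)\big([t^{i}]\Psi_C\big),$$
which is a sum of $e+1$ products of integer bilinear forms.

For the second residue, absorb $1/z=-1/(1-t)\in\mathbb Z[[t]]$ into $\Psi_C$ and take the coefficient of $t^{-1}$. A set with $w(C)=M-2e$ now contributes $e$ products. The total number of products is $S(M)$. ∎

### 2.5. Counting

We use the classical asymptotic formula [Ha]
$$q(m)\sim\frac{\exp(\pi\sqrt{m/6})}{2\cdot24^{1/4}\,m^{3/4}}.$$
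Since $q(m)\ge1$ for $m\ge3$, it gives
$$q(m)=\Theta\big(m^{-3/4}\,2^{c\sqrt m}\big)\quad(m\ge3),\qquad c=\frac{\pi}{\sqrt6\,\ln2}.\tag{8}$$

We have $\sqrt{M-2e}\le\sqrt M-e/\sqrt M$ and $\sum_{e\ge0}(2e+1)2^{-ce/\sqrt M}=O(M)$. So the terms of $S(M)$ with $e\le M/4$ contribute $O(M^{1/4}2^{c\sqrt M})$. The remaining terms contribute $O(M^22^{c\sqrt{M/2}})$. Thus
$$S(M)=O\big(M^{1/4}\,2^{c\sqrt M}\big).\tag{9}$$

Given $r,s\ge2$, take the least $a,b\ge4$ with $q(a)\ge r$ and $q(b)\ge s$. Since $q(3)=1$, we have $q(a-1)<r$ and $q(b-1)<s$. By (8), $a,b=O(L^2)$ and
$$c\sqrt a\le\log r+\tfrac32\log L+O(1),\qquad c\sqrt b\le\log s+\tfrac32\log L+O(1).$$
The triangle inequality in the plane gives
$$c\sqrt M\le L+\tfrac3{\sqrt2}\log L+O(1).$$
By (9), $S(M)=O(L^{1/2+3/\sqrt2}\,2^L)=O(L^32^L)$.

In Proposition 1 put $x'=x$ and $y'=y$, and set the surplus variables to zero. This proves the first assertion of Theorem A.

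Finally, if $-1=c_1^2+\dots+c_\ell^2$ in $\mathbb F$, then
$$fg=\Big(\frac{f+g}2\Big)^2+\sum_{i=1}^{\ell}\Big(c_i\,\frac{f-g}2\Big)^2.$$
So each product costs at most $\ell+1$ squares. This proves Theorem A. ∎

## 3. Proof of Theorem B

Over $\mathbb R$, Section 2 gives only a difference of sums of squares, so a different construction is needed.

The identities of [MO, §8] come from a cubic function $\alpha:\mathbb F_2^m\to\mathbb F_2$ and a set of points satisfying $\alpha(a+b)=1$ for all distinct $a,b$ in the set. We allow $\alpha$ to have any degree. Following an idea of Hrubeš [Hr], we also attach vectors to the points and exempt orthogonal pairs from the condition.

**Definition.** Let $\alpha:\mathbb F_2^m\to\mathbb F_2$ satisfy $\alpha(0)=0$. An *$\alpha$-system of type $(N,d)$* is a list of $N$ pairs $(v_i,a_i)$, where $v_i\in\mathbb Z[1/2]^d$ is a unit vector and $a_i\in\mathbb F_2^m$ is its *label*, such that
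$$i\ne j,\quad\langle v_i,v_j\rangle\ne0\quad\Longrightarrow\quad\alpha(a_i+a_j)=1.$$

The matrix $(\alpha(a+b))_{a,b\in\mathbb F_2^m}$ is alternating, so its rank over $\mathbb F_2$ is an even number $2g$. Put $D(\alpha)=2^{g+1}$.

### 3.1. From systems to identities

The first lemma is the standard representation by Pauli matrices.

**Lemma 4.** *There are symmetric signed permutation matrices $U_a$, $a\in\mathbb F_2^m$, of size $D(\alpha)$, such that*
$$U_a^2=I,\qquad U_aU_b=(-1)^{\alpha(a+b)}U_bU_a.$$

*Proof.* The matrix $(\alpha(a+b))$ defines an alternating form. A symplectic basis modulo its radical gives vectors $p_a,p'_a\in\mathbb F_2^g$ with
$$\alpha(a+b)=p_a\cdot p'_b+p_b\cdot p'_a.$$
On the real space with basis $e_t$, $t\in\mathbb F_2^g$, define $W_ae_t=(-1)^{p'_a\cdot t}e_{t+p_a}$. These matrices satisfy the required commutation rule. Also $W_a^{\mathsf T}=(-1)^{\epsilon_a}W_a$, where $\epsilon_a=p_a\cdot p'_a\in\{0,1\}$.

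Let $J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ and put $U_a=W_a\otimes J^{\epsilon_a}$. The commutation rule is unchanged. Each $U_a$ is symmetric and orthogonal, so $U_a^2=I$. ∎

**Lemma 5.** *If an $\alpha$-system of type $(N,d)$ exists and $n\ge\max(N,D(\alpha))$, then*
$$\sigma_{\mathbb Z[1/2]}(n)\le4n^2\,\frac dN.$$

*Proof.* Let $D=D(\alpha)$. For $x$ of length $N$ and $y$ of length $D$, put $f(x,y)=\sum_ix_i\,v_i\otimes U_{a_i}y$. Then
$$\langle f,f\rangle=\sum_{i,j}x_ix_j\,\langle v_i,v_j\rangle\;y^{\mathsf T}U_{a_i}U_{a_j}y.$$
For $i\ne j$, either $\langle v_i,v_j\rangle=0$ or $U_{a_i}U_{a_j}$ is skew-symmetric. In both cases the term vanishes. So $\langle f,f\rangle=\langle x,x\rangle\langle y,y\rangle$, which is an identity of size $[N,D,dD]$.

Splitting two sets of $n$ variables into blocks gives an identity with $\lceil n/N\rceil\lceil n/D\rceil\,dD\le4n^2d/N$ squares. ∎

### 3.2. Amplification

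We want the ratio $N/d$ to be large. Tensor powers raise it to a power, but they also raise the degree and rank of $\alpha$. (A similar comparison between orthogonal representations and $\mathbb F_2$-rank appears in [LMMOR].)

The next lemma returns to degree two without changing $N/d$. Its cancellation is a signed version of the one in Simon's algorithm [Si]. Let $\mathrm{IP}_h(u,p)=u\cdot p$ be the standard quadratic form on $\mathbb F_2^h\times\mathbb F_2^h$.

**Lemma 6.** *Let $\alpha$ be defined on $\mathbb F_2^m$ with $m$ even, and let $D=D(\alpha)$. An $\alpha$-system of type $(N,d)$ yields an $\mathrm{IP}_m$-system of type $(2^mDN,\,2^mDd)$.*

*Proof.* For $1\le i\le N$, $p\in\mathbb F_2^m$ and $1\le s\le D$, define
$$v_{i,p,s}=2^{-m/2}\,v_i\otimes\sum_{t\in\mathbb F_2^m}(-1)^{p\cdot t}\,e_t\otimes U_{a_i+t}\,e_s,$$
and give it the label $(a_i,p)$. Its coordinates lie in $\mathbb Z[1/2]$. We have
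$$\langle v_{i,p,s},v_{j,p',s'}\rangle=\langle v_i,v_j\rangle\,Z_{ss'},\qquad Z=2^{-m}\sum_t(-1)^{(p+p')\cdot t}\,U_{a_i+t}U_{a_j+t}.$$

If $i=j$, then $Z=\delta_{pp'}I$. So for fixed $i$ the new vectors are orthonormal.

Suppose $i\ne j$ and the inner product is nonzero. Then $\langle v_i,v_j\rangle\ne0$, so $u=a_i+a_j$ satisfies $\alpha(u)=1$. Hence $U_{a_i+t}$ and $U_{a_j+t}$ anticommute for every $t$. The substitution $t\mapsto t+u$ interchanges them, and therefore
$$Z=-(-1)^{(p+p')\cdot u}Z.$$
Since $Z\ne0$, we get $(a_i+a_j)\cdot(p+p')=1$, as required. ∎

Say that an $\mathrm{IP}_h$-system of type $(N,d)$ has *parameters* $(h,\kappa,\nu)$, where $\kappa=\log(N/d)$ and $\nu=\log N$.

**Lemma 7.** *For each integer $T\ge2$, a system with parameters $(h,\kappa,\nu)$ yields one with parameters*
$$h'=2Th,\qquad\kappa'=T\kappa,\qquad\nu'\le T\nu+(h')^T.$$

*Proof.* Take all vectors $v_{i_1}\otimes\dots\otimes v_{i_T}$, with labels $(a_{i_1},\dots,a_{i_T})\in\mathbb F_2^{2Th}$. Put
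$$\alpha(c_1,\dots,c_T)=1+\prod_{k=1}^T\big(1+\mathrm{IP}_h(c_k)\big).$$
Suppose two distinct index tuples give non-orthogonal vectors. Then the factors are non-orthogonal in every position. In a position where the indices differ, $\mathrm{IP}_h$ takes the value 1 on the sum of the labels. So we have an $\alpha$-system of type $(N^T,d^T)$.

The matrix with entries
$$1+\mathrm{IP}_h(u+u',p+p')=(1+u\cdot p)+u'\cdot p'+u\cdot p'+p\cdot u'$$
has rank at most $2h+2$. The matrix $(1+\alpha(a+b))$ is its $T$-th Kronecker power. So $(\alpha(a+b))$ has rank at most $(2h+2)^T+1$. This rank is even, hence at most $(2h+2)^T\le(4h)^T$.

Apply Lemma 6 with $m=2Th$, and note that
$$\log\big(2^mD(\alpha)\big)\le2Th+\tfrac12(4h)^T+1\le(4h)^T\le(h')^T.\qquad∎$$

### 3.3. Iteration

Start with $v_1=v_2=1$ in dimension one, with labels $(0,0)$ and $(1,1)$. This is an $\mathrm{IP}_1$-system with parameters $(1,1,1)$. Each use of Lemma 7 gives
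$$\frac{\nu'}{\kappa'}\le\frac\nu\kappa+\frac{(h')^T}{\kappa'}.\tag{10}$$

Fix $k\ge1$, and apply Lemma 7 in the four consecutive phases below. The last three columns give the values at the end of each phase.

| $T$ | steps | $h$ | $\kappa$ | $h^T/\kappa$ |
|---|---|---|---|---|
| 6 | $3k$ | $(2^{6}3^{3})^k$ | $(2^{3}3^{3})^k$ | $(2^{33}3^{15})^k$ |
| 4 | $2k$ | $(2^{12}3^{3})^k$ | $(2^{7}3^{3})^k$ | $(2^{41}3^{9})^k$ |
| 3 | $3k$ | $(2^{15}3^{6})^k$ | $(2^{7}3^{6})^k$ | $(2^{38}3^{12})^k$ |
| 2 | $8k$ | $(2^{31}3^{6})^k$ | $(2^{15}3^{6})^k$ | $(2^{47}3^{6})^k$ |

Within each phase $h^T/\kappa$ increases, and the largest entry in the last column is $(2^{38}3^{12})^k$. There are $16k$ steps in all. Put $\Gamma=2^{15}3^6$ and $\Lambda=2^{53}3^{18}$. By (10), the final system satisfies
$$\kappa=\Gamma^k,\qquad\nu\le(16k+1)\Lambda^k.$$
The matrix $(\mathrm{IP}_h(a+b))$ has rank at most $2h+2$, so also
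$$\log D(\mathrm{IP}_h)\le h+2\le(16k+1)\Lambda^k.$$

Given large $n$, choose the largest $k$ with $(16k+1)\Lambda^k\le\log n$. Lemma 5 gives
$$\sigma_{\mathbb Z[1/2]}(n)\le4n^2\,2^{-\Gamma^k},\qquad\Gamma^k=(\log n)^{\gamma-o(1)},\qquad\gamma=\frac{\log\Gamma}{\log\Lambda}.$$
Since $\Gamma^{10}/\Lambda^3=3^6/2^9>1$, we have $\gamma>3/10$. Theorem B follows. ∎

## 4. Optimality of the exponent √2

We use the following theorem of OpenAI, in the form stated in [Ra, Definition 4.6 and Theorem 2], specialized to the plane. A *placed tensor* is a tensor each of whose indices is assigned to a point of $\mathbb R^2$, called its *site*.

**Euclidean pricing theorem.** *For every field there is a function $H$ on placed tensors, finite and nonnegative on nonzero tensors and equal to $-\infty$ on zero tensors, with the following properties.*

1. *$H$ is additive under tensor products.*
2. *Applying a linear map to the entire factor at each site does not increase $H$. Adding or deleting a trivial one-dimensional factor does not change $H$.*
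3. *The $m\times m$ identity matrix with its indices at $u$ and $v$, called a wire of dimension $m$, has price $\|u-v\|\log m$.*
4. *If $T_1,T_2$ have the same format and placement, then $H(T_1+T_2)\le\max(H(T_1),H(T_2))+\delta$, where $\delta$ is half the perimeter of the convex hull of the sites.*

*Proof of Corollary C.* The upper bound is Theorem A. For the lower bound we use the wire construction from the proof of [Ra, Lemma 5.2].

Polarizing an identity of size $[r,s,N]$ gives $\langle x,x'\rangle\langle y,y'\rangle=T_1+T_2$, where
$$T_1=\tfrac12\sum_kf_k(x,y)f_k(x',y'),\qquad T_2=\tfrac12\sum_kf_k(x,y')f_k(x',y).$$
Place $x,x',y,y'$ at $e_1,-e_1,e_2,-e_2$, respectively. Then $\delta=2\sqrt2$. Write $a=\log r$ and $b=\log s$. By properties 1 and 3, $H(T_1+T_2)=2a+2b$.

For $\varepsilon>0$ let $u=(u_1,u_2)=\varepsilon(a,b)/L$, so that $\|u\|=\varepsilon$. Take five wires:

- two of dimension $r$, joining $e_1$ to $u$ and $-e_1$ to $-u$;
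- two of dimension $s$, joining $e_2$ to $u$ and $-e_2$ to $-u$;
- one of dimension $N$, joining $u$ to $-u$.

The coefficients of the forms $f_k$ define linear functionals at $u$ and $-u$ that turn the product of these wires into $T_1$. Hence
$$H(T_1)\le2a\|e_1-u\|+2b\|e_2-u\|+2\varepsilon\log N.$$
Reflecting the construction in the horizontal axis gives the same bound for $H(T_2)$.

Now $\|e_i-u\|\le\frac12(1+\|e_i-u\|^2)=1-u_i+\varepsilon^2/2$. Property 4 therefore gives
$$2a+2b\le2a+2b-2\varepsilon L+\varepsilon^2(a+b)+2\varepsilon\log N+2\sqrt2.$$
Since $a+b\le\sqrt2\,L$, we obtain
$$\log N\ge L-\frac{\varepsilon L}{\sqrt2}-\frac{\sqrt2}{\varepsilon}.$$
Taking $\varepsilon=\sqrt{2/L}$ yields $\log N\ge L-2\sqrt L$. ∎

## References

[Bo] R. Borcherds, *Vertex algebras, Kac–Moody algebras, and the Monster*, Proc. Nat. Acad. Sci. USA 83 (1986), 3068–3071.

[Ha] P. Hagis, *Partitions into odd and unequal parts*, Amer. J. Math. 86 (1964), 317–324.

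[Hr] P. Hrubeš, *A subquadratic upper bound on sum-of-squares composition formulas*, CCC 2024, LIPIcs 300, 12:1–12:11. Extended version: ECCC TR24-099.

[HWY] P. Hrubeš, A. Wigderson, A. Yehudayoff, *Non-commutative circuits and the sum-of-squares problem*, J. Amer. Math. Soc. 24 (2011), 871–898.

[Ka] V. Kac, *Vertex Algebras for Beginners*, 2nd ed., Amer. Math. Soc., 1998.

[LMMOR] D. Leung, L. Mančinska, W. Matthews, M. Ozols, A. Roy, *Entanglement can increase asymptotic rates of zero-error classical communication over classical channels*, Comm. Math. Phys. 311 (2012), 97–111.

[LMO] A. Lenzhen, S. Morier-Genoud, V. Ovsienko, *New solutions to the Hurwitz problem on square identities*, J. Pure Appl. Algebra 215 (2011), 2903–2911.

[MO] S. Morier-Genoud, V. Ovsienko, *A series of algebras generalizing the octonions and Hurwitz–Radon identity*, Comm. Math. Phys. 306 (2011), 83–118; arXiv:1003.0429.

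[Ra] R. Raz, *Exponential lower bounds for non-commutative circuits*, arXiv:2612.06725 (2026).

[Sh] D. B. Shapiro, *Compositions of Quadratic Forms*, de Gruyter, 2000.

[Si] D. Simon, *On the power of quantum computation*, SIAM J. Comput. 26 (1997), 1474–1483.

[ZZ] C. Zhang, H. Zhu, *The Hurwitz sum-of-squares problem depends on the base field*, arXiv:2605.00590 (2026).
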